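\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}_2}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Lev}{\mathcal{L}_{h,e}}
\newcommand{\Vah}{\mathcal{V}_{a,h,e}}
\newcommand{\Xmu}{\mathfrak{X}_\mu(M)}
\newcommand{\sv}{\mathsf{v}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\acn}{acn}
\DeclareMathOperator{\inte}{int}

\title[Non-mixing of the 3D Euler equations in Sobolev topologies]{Knotted vorticities and non-mixing of the 3D Euler equations in Sobolev topologies}
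\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cardona and Torres de Lizaur showed that the Euler flow of a closed Riemannian three-manifold is non-mixing in the $C^1$-topology when the helicity is non-zero and the energy is large. We prove non-mixing in the $W^{1,p}$-topology for every $3/2\le p\le\infty$. This range includes $H^1$ and reaches the critical exponent for the helicity. The result holds for every helicity, every positive energy and every homotopy class of the vorticity. It is also local: each open set of the phase space contains infinitely many open subsets that are never joined by a solution. For finite $p$ these subsets are separated by a first integral obtained from the torsion order of link Floer homology, which we control under $L^{3/2}$-small perturbations of the vorticity.
\end{abstract}

\maketitle

\section{Introduction}

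Let $(M,g)$ be a closed, connected, oriented Riemannian three-manifold with volume form $\mu$. The velocity $u$ and the pressure $P$ of an inviscid incompressible fluid in $M$ satisfy the Euler equations
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t u+\nabla_u u=-\nabla P,\\
\operatorname{div}u=0.
\end{cases}
\end{equation}
They generate a local flow $\varphi_t$ on the space $\Xmu$ of smooth divergence-free vector fields \cite{EM}. We write $\varphi_t(U)$ for the image of the part of $U$ on which $\varphi_t$ is defined. The flow is called non-mixing on an invariant set if that set has two non-empty open subsets such that no solution starting in the first one ever visits the second. The weaker the topology, the stronger this property is.

Khesin, Kuksin and Peralta-Salas \cite{KKPS} used KAM theory to prove non-mixing in the $C^k$-topology for $k>4$. In \cite{KKP2} they obtained local versions near certain steady states, for $k>10$. Khesin, Misio{\l}ek and Shnirelman \cite[Problem 31]{KMS} asked whether the regularity can be lowered, and Cardona and Torres de Lizaur \cite{CT} reached the $C^1$-topology. To state their theorem, let $\Lev\subset\Xmu$ be the set of fields with helicity $\int_M g(u,\curl u)\mu=h$ and energy $\int_M g(u,u)\mu=e$. Given a homotopy class $a$ of non-vanishing vector fields, let $\Vah\subset\Lev$ consist of the fields whose curl has no zeros and belongs to $a$. Both sets are invariant. The main theorem of \cite{CT} says that if $h\neq0$ and $e\ge e_0(a,h)$, then $\varphi_t$ is non-mixing on $\Vah$ for the $C^1$-topology. One of the two open sets is made of contact type vorticities, which is why $h=0$ is excluded.

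More recently, Cardona, Chaidez and Torres de Lizaur \cite{CCT} proved that coadjoint orbits are nowhere dense in the helicity levels. On homology spheres they also found invariants that are everywhere independent of the helicity. These results are local, but they use the $C^1$-topology on the vorticity, which involves two derivatives of the velocity.

Our main result is the following. On smooth fields, the $W^{1,\infty}$-topology is the $C^1$-topology.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed Riemannian three-manifold, $a$ a homotopy class of non-vanishing vector fields, $h\in\R$ and $e>0$. Then $\Vah$ is not empty. Endow it with the $W^{1,p}$-topology, where $3/2\le p\le\infty$. Every non-empty open subset of $\Vah$ contains non-empty open sets $U_1,U_2,\dots$ such that
$$\varphi_t(U_i)\cap U_j=\emptyset$$
for all $i\ne j$ and all $t$. For $p<\infty$ the same holds in $\Lev$.
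\end{theorem}

This improves the theorem of \cite{CT} in three ways. The topology is weaker; for $p=2$ it is the one defined by the energy and the enstrophy. There is no restriction on $h$ or on $e>0$. Finally, mixing fails inside every open set.

The invariant tori of \cite{KKPS} and the contact type condition of \cite{CT} do not survive $L^p$-small changes of the vorticity. Neither does the homotopy class: each $\Vah$ is $W^{1,p}$-dense in $\Lev$ for finite $p$ (Proposition \ref{prop:dense}). We use instead the first integral described in our second theorem.

\begin{theorem}\label{thm:integral}
On every closed Riemannian three-manifold the Euler equations have a first integral $\cT:\Xmu\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item It is lower semicontinuous in $W^{1,1}$, and $\cT(u)\le C(M,g)\norm{\curl u}_{L^{3/2}}$.
\item It is $W^{1,3/2}$-continuous at every field whose vorticity has no zeros and whose closed vortex lines fill a set of measure zero.
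\item For $3/2\le p<\infty$, $h\in\R$ and $e>0$, every non-empty $W^{1,p}$-open subset of $\Lev$ contains non-empty open sets $U,U'$ with $\sup_U\cT<\inf_{U'}\cT$.
\end{enumerate}
\end{theorem}

This is compatible with the uniqueness of the helicity proved in \cite{EPT}, which concerns differentiable functionals. To define $\cT$ we approximate the vorticity by long links and normalize a link invariant. This idea goes back to Arnold \cite{Ar}. The closest precedents are the asymptotic crossing number of Freedman and He \cite{FH}, whose $L^{3/2}$ estimate we use, and the trunkenness of Dehornoy and Rechtman \cite{DR}. Our link invariant is the torsion order of link Floer homology, studied by Alishahi and Eftekhary \cite{AE} and by Juh\'asz, Miller and Zemke \cite{JMZ}. For knots in $S^3$, its behavior under band moves is due to \cite{JMZ}, under tangle replacements to Eftekhary \cite{Ef}, and under cabling to Hom, Lidman and Park \cite{HLP}. What makes it useful here is that a link can be cut along a surface at a cost bounded by the number of intersection points. In the limit this number becomes the unsigned flux of the vorticity, which is controlled by integral norms. The case $p=\infty$ of Theorem \ref{thm:main} has a separate, elementary proof.

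The exponent $3/2$ is the smallest one for which the helicity is continuous in $W^{1,p}$. On the three-sphere it is also the limit for any argument that only uses the diffeomorphism type of the vorticity two-form, see Remark \ref{rem:sharp}. We do not decide whether the Euler flow mixes in weaker topologies, nor whether $\cT$ is continuous everywhere.

Section \ref{s:prelim} fixes the notation and explains how to restore the energy and the helicity after a perturbation. Section \ref{s:links} contains the facts about links. In Section \ref{s:functional} we define $\cT$ and prove the first two items of Theorem \ref{thm:integral}. Section \ref{s:data} constructs dense sets of initial conditions, and Section \ref{s:main} completes the proofs of both theorems.

\section{Vorticity two-forms and classical invariants}\label{s:prelim}

\subsection{Notation}
Fields and forms are smooth. For $u\in\Xmu$ we put $\omega_u=du^\flat=\iota_{\curl u}\mu$ and
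$$\cE(u)=\int_M g(u,u)\,\mu,\qquad \cH(u)=\int_M u^\flat\wedge\omega_u .$$
Both functionals are continuous in $W^{1,3/2}$, since this space embeds in $L^3$. If $u_t$ solves \eqref{eq:euler} and $\phi_t$ is the isotopy that it generates, Kelvin's theorem states that
\begin{equation}\label{eq:kelvin}
\phi_t^*u_t^\flat-u_0^\flat\ \text{ is exact},\qquad\text{and hence}\qquad \phi_t^*\omega_{u_t}=\omega_{u_0}.
\end{equation}
By Hodge theory, for each exact two-form $\eta$ there is $v\in\Xmu$, depending linearly on $\eta$, with
\begin{equation}\label{eq:hodge}
\omega_v=\eta,\qquad \norm{v}_{W^{1,p}}\le C_p\norm{\eta}_{L^p}\quad(1<p<\infty).
\end{equation}

Let $B_r\subset\R^3$ be the closed ball of radius $r$ about the origin. A \emph{chart} is an orientation-preserving embedding $\psi:B_3\to M$, and its \emph{core} is $\psi(\inte B_1)$. When working in a chart we identify $B_3$ with its image, and we compute norms on its subsets with the Euclidean metric.

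\subsection{Restoring the energy and the helicity}
From now on $h\in\R$ and $e>0$ are fixed. Local corrections of the helicity alone appear in \cite[Section 3]{CCT}.

\begin{lemma}\label{lem:correct}
Let $D\subset M$ be a non-empty open set.
\begin{enumerate}
\item Some field in $\Lev$ is supported in $D$.
\item Let $u\in\Lev$, and let $u_n\in\Xmu$ converge to $u$ in $W^{1,3/2}$. There are numbers $s_n\to1$ and fields $w_n\in\Xmu$, supported in $D$ and tending to $0$ in $C^\infty$, such that $s_n(u_n+w_n)\in\Lev$ for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the quadratic form $Q=\cH-(h/e)\cE$. A non-zero field with $Q=0$ has a positive multiple in $\Lev$. Near a point of $D$ take coordinates in which $\mu$ is the standard volume form and $g$ is Euclidean at the origin. Let $v$ be a compactly supported divergence-free field in $\R^3$ with Euclidean helicity $c\ne0$. A reflection changes the sign of $c$. As $r\to0$, the field $v(x/r)$ has helicity $(c+o(1))r^2$ and energy $O(r^3)$. Hence there are $v_\pm\in\Xmu$, with disjoint supports in $D$, such that $Q(v_\pm)=\pm1$. A multiple of $v_++v_-$ proves (1).

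The function $Q(u+sv_++tv_-)=c_1s+c_2t+s^2-t^2$ takes both signs in every disc about the origin of the $(s,t)$-plane. Given such a disc, $Q(u_n+sv_++tv_-)$ takes both signs in it for large $n$, so it has a zero there. This gives $w_n$, and we set $s_n=(e/\cE(u_n+w_n))^{1/2}$.
\end{proof}

\section{The torsion order of links}\label{s:links}

All links are smooth and oriented, and their total class in $H_1(M;\Z)$ is zero. Links in $\R^3$ are regarded as links in $S^3$.

\subsection{Definition and basic properties}
We recall the version of link Floer homology \cite{OS} used in \cite[Section 3]{JMZ}; see \cite{Z1,Z2} for links in arbitrary three-manifolds. Let $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,\mathbf w,\mathbf z)$ be an admissible multi-pointed Heegaard diagram of a link $K\subset M$. The complex $C(K)$ is the free $\F[\sv]$-module generated by $\mathbb T_\alpha\cap\mathbb T_\beta$, with all $\mathrm{Spin}^c$ structures included. Its differential counts holomorphic discs $\phi$ of index one with $n_{\mathbf w}(\phi)=0$, weighted by $\sv^{n_{\mathbf z}(\phi)}$. We use the following known facts.
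\begin{itemize}
\item[-] The homology $H(K)$ depends only on the diffeomorphism type of the oriented pair $(M,K)$ with its basepoints. Adding a pair of basepoints replaces it by two copies of itself \cite{Z1,Z2}.
\item[-] Because of the Alexander grading, $H(K)$ is a finite sum of modules $\F[\sv]$ and $\F[\sv]/(\sv^k)$.
\item[-] There is at least one free summand. Indeed, setting $\sv=1$ in $C(K)$ computes a sum of copies of $\widehat{HF}(M)$, and this group is never zero \cite[Theorem 1.2]{AL}.
\end{itemize}
The \emph{torsion order} $\Ord(K)$ is the least $k\ge0$ such that $\sv^k$ annihilates the torsion submodule of $H(K)$. It does not depend on the basepoints. It vanishes for the unknot in $S^3$, and we set $\Ord(\emptyset)=0$.

The next properties are known in $S^3$. We include proofs because we need the first two in any $M$. The first proof adapts the saddle maps of grid homology \cite[Chapter 8]{OSS}.

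\begin{prop}\label{prop:ord}\
\begin{enumerate}
\item If $K'$ is obtained from $K$ by an oriented band move, then $|\Ord(K)-\Ord(K')|\le1$.
\item If $L$ lies in a ball disjoint from $K$, then $\Ord(K\cup L)=\max\{\Ord(K),\Ord(L)\}$, where $\Ord(L)$ is computed in $S^3$.
\item For $m\geq2$, the $(m,6m+1)$-cable $J_m$ of the right-handed trefoil has $\Ord(J_m)\ge2m-1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The links agree outside a ball $B$, in which they have the following form. There are four equally spaced points $z_1,w_1,z_2,w_2$ on the equator, $K\cap B$ consists of the chords $z_iw_i$, and $K'\cap B$ consists of the chords $z_iw_{3-i}$. Let $\alpha_0\subset\partial B$ be the great circle through $z_1$, $z_2$ and the poles.

Put $K$ in bridge position, with an $\alpha$-handlebody made of $B$, of further balls containing one trivial arc each, and of one-handles disjoint from $K\cup\alpha_0$. As $\alpha$-curves take $\alpha_0$ and the belt circles of the handles. Choose $\beta$-curves that avoid the basepoints and make the diagram admissible for $\mathbf w$. Pushing each $z_i$ slightly off $\alpha_0$ towards $w_i$ gives a diagram for $K$. Pushing it towards $w_{3-i}$ gives a diagram for $K'$. Call the resulting sets of basepoints $\mathbf z$ and $\mathbf z'$.

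The two complexes have the same generators and count the same discs. Let $\phi$ be a disc from $\mathbf x$ to $\mathbf y$. The part of the boundary of its domain that lies on $\alpha_0$ is a path between the $\alpha_0$-coordinates of $\mathbf x$ and $\mathbf y$. The number $n_{\mathbf z}(\phi)-n_{\mathbf z'}(\phi)$ is the difference of the multiplicities of this path at $z_1$ and $z_2$. Therefore
$$n_{\mathbf z}(\phi)-n_{\mathbf z'}(\phi)=\epsilon(\mathbf x)-\epsilon(\mathbf y),$$
where $\epsilon$ is the indicator function of one of the two arcs of $\alpha_0\setminus\{z_1,z_2\}$, evaluated at the $\alpha_0$-coordinate. It follows that $\Phi(\mathbf x)=\sv^{\epsilon(\mathbf x)}\mathbf x$ and $\Psi(\mathbf x)=\sv^{1-\epsilon(\mathbf x)}\mathbf x$ define chain maps $C(K)\to C(K')$ and $C(K')\to C(K)$. Both compositions are multiplication by $\sv$. If $k=\Ord(K)$ and $c\in H(K')$ is torsion, then $\sv^{k+1}c=\Phi(\sv^k\Psi c)=0$. The other inequality is symmetric.

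(2) Take the connected sum of diagrams of $(M,K)$ and $(S^3,L)$ in regions that contain $\mathbf w$-basepoints. Add an $\alpha$-curve and a $\beta$-curve around the neck, meeting twice. This is a diagram of $K\cup L$. The regions on both sides of the neck are forbidden, and the two new bigons cancel. So $C(K\cup L)$ is the sum of two copies of $C(K)\otimes_{\F[\sv]}C(L)$. Both factors have a free summand in homology, and the claim follows from the K\"unneth formula. If $K$ is empty, no curves are added and the complex is $\widehat{CF}(M)\otimes C(L)$.

(3) The knot $J_m$ is an L-space knot \cite{He}. The torsion order of an L-space knot is the largest gap between consecutive exponents of its Alexander polynomial \cite[Section 5]{JMZ}. Here this polynomial is
$$(1-t^m+t^{2m})\,\frac{(1-t)(1-t^{m(6m+1)})}{(1-t^m)(1-t^{6m+1})}=1-t+t^{2m}+O(t^{2m+1}).\qedhere$$
\end{proof}

In particular, adding small split unknots does not change the torsion order.

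Suppose that the boundary of a ball $B\subset M$ meets $K$ transversely in $2k$ points. Choose $k$ disjoint arcs in $\partial B$, each joining an incoming point to an outgoing one. Band moves along these arcs turn $K$ into the union of a link $K^{\rm in}$ inside $B$ and a link $K^{\rm out}$ outside it. They are obtained by closing $K\cap B$ and $K\setminus B$ with the arcs. By Proposition \ref{prop:ord},
\begin{equation}\label{eq:cut}
\big|\Ord(K)-\max\{\Ord(K^{\rm in}),\Ord(K^{\rm out})\}\big|\le k .
\end{equation}
Now identify $B$ with a ball in $\R^3$, and let $L\subset\R^3$ be a link that agrees with $K$ near $\partial B$. Applying \eqref{eq:cut} three times with the same arcs gives
\begin{equation}\label{eq:paste}
\Ord\big((K\setminus B)\cup(L\cap B)\big)\le\max\{\Ord(K),\Ord(L)\}+2k .
\end{equation}

\subsection{An upper bound}

\begin{lemma}\label{lem:crossing}
There is a universal constant $C$ such that $\Ord(L)\le C\sqrt n$ for every link $L\subset S^3$ with crossing number at most $n$.
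\end{lemma}

\begin{proof}
Let $f(n)$ be the supremum of $\Ord$ over these links. The oriented smoothing of a crossing is a band move, so $f(n)\le n$.

We use the planar separator theorem in the form of \cite{Mi,AST}. For a loopless graph with $n$ vertices in $S^2$, it gives a simple closed curve that meets the graph only in vertices, passes through at most $3\sqrt n$ of them, and leaves at most $2n/3$ on each side. Apply it to a minimal diagram of $L$, after discarding the circles without crossings, and push the curve off the crossings. The curve now meets the diagram transversely in at most $12\sqrt n$ points. For large $n$ it leaves at most $3n/4$ crossings on each side.

As long as intersection points remain, two consecutive ones have opposite signs. A band move along the arc between them removes both and creates no crossing. After at most $6\sqrt n$ moves the diagram is split by the curve. Thus $f(n)\le f(\lfloor3n/4\rfloor)+6\sqrt n$ for large $n$, and the lemma follows by summing a geometric series.
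\end{proof}

\subsection{A lower bound}\label{ss:tube}
Fix a closed tubular neighborhood $\Theta\cong D^2\times S^1$ of a right-handed trefoil in $\inte B_1$, and a cooriented meridian disc $\Delta=D^2\times\{\mathrm{pt}\}$. Fix also a smooth triangulation of $E=B_2\setminus\inte\Theta$ that has $\partial\Delta$ in its one-skeleton. Let $Y$ be its two-skeleton.

\begin{lemma}\label{lem:tube}
There is a constant $A$ with the following property. In a chart of $M$, let $K\subset M$ be a link that avoids the edges of $Y$ and is transverse to its triangles and to $\Delta$. Let $y=\#(K\cap Y)$, and let $d_\pm$ be the numbers of positive and negative points of $K\cap\Delta$. Then
$$\Ord(K)\ge d_+-1-A(y+d_-).$$
\end{lemma}

\begin{proof}
The implied constants below depend only on the triangulation. The algebraic intersection numbers of $K$ with the triangles form an integral two-cochain $c$ on $E$, of $\ell^1$-norm at most $y$. Adding $\Delta$ and the rest of $\Theta$ as cells, $c$ extends to a cocycle on the ball $B_2$. So $c$ is a coboundary. By fixing primitives for a basis of the lattice of coboundaries, we can write $c=\delta b$ with $\norm{b}_{\ell^1}=O(y)$.

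Around each edge $\ell$ add $|b(\ell)|$ small split unknots, oriented so as to cancel $c$. This creates $O(y)$ intersections with $Y\cup\Delta$ and does not change the torsion order. Each triangle now has algebraic intersection zero with the link.

Two points of opposite signs in a triangle, or in $\Delta$, are removed by a band move along an arc that joins them in that surface. After $O(y+d_-)$ moves we obtain a link $K_1$ that is disjoint from $Y$ and meets $\Delta$ in $m\ge d_+-O(y+d_-)$ points, all of the same sign. Each component of $K_1$ lies in $\Theta$, in a tetrahedron of $E$, or outside $B_2$. By Proposition \ref{prop:ord}(2), the link $K_2=K_1\cap\Theta\subset S^3$ satisfies $\Ord(K_2)\le\Ord(K_1)$.

It remains to show that $\Ord(K_2)\ge m-1$, and we may assume $m\ge2$. Remove a thin collar of $\Delta$ from $\Theta$ to obtain a ball $B$, whose boundary meets $K_2$ in $2m$ points. We can place $J_m$ in $\Theta$ so that it agrees with $K_2$ in the collar and is a braid in $B$. A braid is isotopic, with fixed endpoints, to $m$ disjoint arcs in $\partial B$. If we use these arcs in \eqref{eq:cut}, then $K_2^{\rm out}$ is isotopic to $J_m$. Hence $\Ord(K_2)\ge(2m-1)-m$.
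\end{proof}

\section{A semicontinuous invariant of vorticities}\label{s:functional}

\subsection{Approximation by links}
A \emph{test function} is a continuous function $F:TM\to\R$ with $F(t\xi)=tF(\xi)$ for $t\ge0$. For a link $K$, the integral $\int_KF$ of $F$ on its velocity vector does not depend on the parametrization.

\begin{defi}\label{def:T}
Let $\omega=\iota_X\mu$ be an exact two-form. A sequence of links $K_n$ and real numbers $N_n\to\infty$ \emph{approximates} $\omega$ if
$$\frac1{N_n}\int_{K_n}F\longrightarrow\int_MF(X)\,\mu$$
for every test function $F$. We set
$$\cT(\omega)=\inf\Big\{\liminf_{n\to\infty}\frac{\Ord(K_n)}{N_n}\ :\ (K_n,N_n)\text{ approximates }\omega\Big\},$$
with $\inf\emptyset=\infty$. For $u\in\Xmu$ we write $\cT(u)=\cT(\omega_u)$.
\end{defi}

This is weak convergence of positive measures on the unit tangent bundle. It can be checked on a countable family of Lipschitz test functions, so diagonal arguments apply.

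\begin{lemma}\label{lem:basic}
We have $\cT(0)=0$ and $\cT(\lambda\omega)=\lambda\cT(\omega)$ for $\lambda>0$. The functional $\cT$ is lower semicontinuous for the $L^1$-norm of $\omega$, and it is invariant under orientation-preserving diffeomorphisms. In particular, it is constant along solutions of \eqref{eq:euler}.
\end{lemma}

\begin{proof}
The empty link approximates $0$, and homogeneity follows by rescaling $N_n$. If $X_j\to X$ in $L^1$, then $\int F(X_j)\mu\to\int F(X)\mu$ for every Lipschitz test function. A diagonal choice among almost optimal sequences for the $X_j$ gives the semicontinuity. The density $F(X)\mu$ is unchanged when $(X,\mu)$ is replaced by $(X/f,f\mu)$ with $f>0$, so it depends only on $\omega$ and on the orientation. Diffeomorphisms therefore carry approximating sequences to approximating sequences. The last claim follows from \eqref{eq:kelvin}.
\end{proof}

\begin{lemma}\label{lem:euclid}
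Let $\sigma$ be a closed two-form on $\R^3$ supported in $B_3$, and let $N_n\to\infty$. There are links $L_n\subset B_5$ such that $(L_n,N_n)$ approximates $\sigma$ and
$$\limsup_{n\to\infty}\frac{\Ord(L_n)}{N_n}\le C\norm{\sigma}_{L^{3/2}},$$
where $C$ is universal.
\end{lemma}

\begin{proof}
Let $X$ be the vector field dual to $\sigma$. Take the first $j$ points of an equidistributed sequence in $B_3$, follow the orbit of each for a time $T$, and close it with a straight segment. Give the resulting loops the weight $\operatorname{vol}(B_3)/(jT)$. The flow preserves volume, so as $j\to\infty$ the weighted integral of a test function $F$ over the orbit segments tends to $\int F(X)\,dx$. The straight segments contribute $O(1/T)$. We let $T\to\infty$ and approximate the loops in $W^{1,1}$ by disjoint embedded ones. This gives a sequence $(Z_k,M_k)$ that approximates $\sigma$, with $Z_k\subset B_4$.

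To control the crossings we use random translates. Let $\rho$ be a smooth probability density supported in $B_\delta$, with $\delta<1$. Let $f_k$ be the convolution of $\rho$ with the length measure of $Z_k$. Then $f_k/M_k\to\rho*|X|$ uniformly, so
$$\limsup_{k\to\infty}\ \norm{f_k}_{L^{3/2}}/M_k\le\norm\sigma_{L^{3/2}}.$$
Put $m=\lfloor N_n/M_k\rfloor$ and $L=\bigcup_{i=1}^m(Z_k+\xi_i)$, where the $\xi_i$ are independent with density $\rho$. Almost surely $L$ is embedded. As in \cite{FH}, the number of crossings of $L$, averaged over all directions of projection, is
$$\acn(L)=\frac1{4\pi}\int_L\int_L\frac{|\det(\dot x,\dot y,x-y)|}{|x-y|^3},$$
which is finite for smooth links. For two different translates we bound the integrand by $|x-y|^{-2}$. The Hardy--Littlewood--Sobolev inequality then gives
$$\mathbb E\,\acn(L)\le m\acn(Z_k)+\frac{m^2}{4\pi}\iint\frac{f_k(x)f_k(y)}{|x-y|^2}\,dx\,dy\le m\acn(Z_k)+Cm^2\norm{f_k}^2_{L^{3/2}}.$$
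Choose the $\xi_i$ so that $\acn(L)$ obeys this bound. Let $n\to\infty$, then $k\to\infty$, then $\delta\to0$. In this iterated limit $N_n^{-1}\int_LF$ tends to $\int F(X)\,dx$, for any choice of the $\xi_i\in B_\delta$. By Lemma \ref{lem:crossing}, the upper limit of $\Ord(L)/N_n$ is at most $C\norm\sigma_{L^{3/2}}$. A diagonal choice of $k$ and $\delta$ in terms of $n$ finishes the proof.
\end{proof}

\subsection{Changing the vorticity in a ball}
The following inequality is our main tool.

\begin{prop}\label{prop:surgery}
There is a universal constant $C$ such that, if two exact two-forms $\omega_0,\omega_1$ on $M$ coincide outside the ball $B_1$ of some chart, then
$$\cT(\omega_1)\le\max\big\{\cT(\omega_0),\,C\norm{\omega_1}_{L^{3/2}(B_3)}\big\}+C\norm{\omega_1}_{L^1(B_2\setminus B_1)} .$$
\end{prop}

\begin{proof}
We may assume that $\cT(\omega_0)$ is finite. Take $(K_n,N_n)$ approximating $\omega_0$ with $\Ord(K_n)/N_n\to\cT(\omega_0)$. On $B_3$ the form $\omega_1$ has a primitive $\beta$ with $\norm\beta_{L^{3/2}}\le C\norm{\omega_1}_{L^{3/2}(B_3)}$, see \cite{IL}. Let $\sigma=d(\chi\beta)$, where $\chi$ is a fixed cutoff supported in $\inte B_3$ and equal to $1$ on $B_2$. Then $\sigma=\omega_1$ on $B_2$ and $\norm\sigma_{L^{3/2}}\le C\norm{\omega_1}_{L^{3/2}(B_3)}$. Let $L_n$ be given by Lemma \ref{lem:euclid} for $\sigma$ and the same $N_n$. We will glue $L_n$ to $K_n$ along a sphere in the shell $B_2\setminus B_1$, where $\sigma=\omega_0$. Put $\Lambda=\norm{\omega_1}_{L^1(B_2\setminus B_1)}$.

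\smallskip
\emph{Choice of the sphere.} For almost every $r\in(1,2)$ the sphere $\partial B_r$ is transverse to both links. Let $K_n^\pm(r)$ and $L_n^\pm(r)$ be the sets of outgoing and incoming intersection points, and let $b_n(r)$ be the sum of their four cardinalities. By the coarea inequality,
$$\int_1^2b_n(r)\,dr\le(2\Lambda+o(1))N_n.$$
Let $\mathcal F$ be the set of $1$-Lipschitz functions on the unit sphere that vanish at a fixed point, extended to be constant on rays. For $f\in\mathcal F$ put
$$G_{n,f}(r)=\frac1{N_n}\Big(\sum_{K_n^+(r)\sqcup L_n^-(r)}f-\sum_{L_n^+(r)\sqcup K_n^-(r)}f\Big),\qquad G_n=\sup_{f\in\mathcal F}G_{n,f}.$$
The increment of $G_{n,f}$ between two radii is the integral of $df/N_n$ over the part of the cycle $K_n-L_n$ between the two spheres. So $G_{n,f}$ is bounded in $BV(1,2)$. For $\theta\in C_c(1,2)$ we have
$$\int_1^2\theta\, G_{n,f}\,dr=\frac1{N_n}\int_{K_n-L_n}f\,\theta(|x|)\,d|x|\longrightarrow0,$$
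because both sequences have the same limit in the shell. Since $BV$ embeds compactly in $L^1$, it follows that $G_{n,f}\to0$ in $L^1$. The set $\mathcal F$ is compact in $C^0$, and $|G_{n,f}-G_{n,f'}|\le\norm{f-f'}_{C^0}\,b_n/N_n$. Therefore $G_n\to0$ in $L^1$. By Chebyshev's inequality there are transverse radii $r_n$ with
$$b_n(r_n)\le(6\Lambda+o(1))N_n,\qquad G_n(r_n)\to0.$$
Passing to a subsequence, we assume that $r_n$ converges.

\smallskip
\emph{Gluing.} We work on $\partial B_{r_n}$. By Kantorovich--Rubinstein duality there is a bijection from $K_n^+\sqcup L_n^-$ to $L_n^+\sqcup K_n^-$ that moves the points a total distance $o(N_n)$. Next to each point of $L_n^-$, add to $K_n$ a tiny split unknot that crosses the sphere twice. Next to each point of $K_n^-$, add such an unknot to $L_n$. Each of the new links meets the sphere in $b_n(r_n)$ points. The two sets of points are related by a sign-preserving bijection with total displacement $o(N_n)$.

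Move all the points simultaneously along minimizing geodesics of the sphere. After a small perturbation they do not collide, so the motion extends to an isotopy of the sphere. Perform this isotopy on $L_n$ in a very thin collar, and straighten the strands. Then $L_n$ agrees with $K_n$ near the sphere. Neither torsion order has changed, and the arcs that were added or removed have total length $o(N_n)$.

Let $K_n'$ be equal to $L_n$ in $B_{r_n}$ and to $K_n$ outside. It is null-homologous, since it differs from $K_n$ inside a ball. The limit measures give no mass to spheres, so $(K_n',N_n)$ approximates $\omega_1$. By \eqref{eq:paste},
$$\Ord(K_n')\le\max\{\Ord(K_n),\Ord(L_n)\}+b_n(r_n).$$
We divide by $N_n$ and pass to the limit.
\end{proof}

\begin{corollary}\label{cor:cover}
Suppose that the cores of the charts $\psi_1,\dots,\psi_m$ cover $M$. For all exact two-forms $\omega,\omega'$,
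$$\cT(\omega')\le\cT(\omega)+C\sum_{j=1}^m\norm{\psi_j^*\omega}_{L^{3/2}(B_3)}+C'\norm{\omega'-\omega}_{L^{3/2}},$$
where $C$ is universal and $C'$ depends on $(M,g)$ and on the charts.
\end{corollary}

\begin{proof}
By \eqref{eq:hodge}, $\omega'-\omega=d\beta$ with $\norm\beta_{L^{3/2}}\le C'\norm{\omega'-\omega}_{L^{3/2}}$. Let $\chi_j$ be a partition of unity subordinate to the cores, and put $\omega_j=\omega+d((\chi_1+\dots+\chi_j)\beta)$. Proposition \ref{prop:surgery} and H\"older's inequality give $\cT(\omega_j)\le\cT(\omega_{j-1})+C\norm{\psi_j^*\omega_j}_{L^{3/2}(B_3)}$. We add these inequalities.
\end{proof}

The case $\omega=0$, together with Lemma \ref{lem:basic}, shows that $\cT$ is a finite first integral and proves Theorem \ref{thm:integral}(1).

\subsection{A knotted vortex tube}
On the solid torus $\Theta\cong D^2\times S^1$ of Section \ref{ss:tube}, let $\sigma_*$ be the pullback of a non-negative two-form on $D^2$ with integral $1$ and support in the interior. Extend it by zero to $\R^3$.

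\begin{prop}\label{prop:positive}
If $\omega$ is exact and equals $\lambda\sigma_*$ on the ball $B_3$ of some chart, with $\lambda>0$, then $\cT(\omega)\ge\lambda$.
\end{prop}

\begin{proof}
Let $(K_n,N_n)$ approximate $\omega$, and let $X$ be the Euclidean dual of $\omega$ in the chart. Choose $\delta>0$ so small that, for $|\xi|\le\delta$, the translate $Y+\xi$ misses the support of $X$, and $X$ crosses $\Delta+\xi$ positively with total flux $\lambda$. For almost every $\xi$, Lemma \ref{lem:tube} applies to $K_n$ in the translated picture. Call the three intersection numbers $y(\xi)$ and $d_\pm(\xi)$.

Let $\rho$ be a smooth probability density supported in $B_\delta$, and let $\nu$ be the unit normal of $\Delta$. By the area formula, $\int\rho(\xi)d_\pm(\xi)\,d\xi=\int_{K_n}F_\pm$ for the test functions
$$F_\pm(x,\dot x)=\int_\Delta\rho(x-q)\,(\dot x\cdot\nu(q))_\pm\,dq .$$
Hence $N_n^{-1}\int\rho\, d_\pm$ converges to $\int\rho(\xi)\int_{\Delta+\xi}(X\cdot\nu)_\pm\,d\xi$. This equals $\lambda$ for $d_+$ and $0$ for $d_-$. In the same way $N_n^{-1}\int\rho\, y\to0$. Averaging the inequality of Lemma \ref{lem:tube} gives $\liminf\Ord(K_n)/N_n\ge\lambda$.
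\end{proof}

\subsection{Points of continuity}
This subsection is not needed for Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:integral}(2)]
Let $\omega=\omega_u$, and let $\gamma_t$ be the flow of $\curl u$. Call $\norm{\psi^*\omega}_{L^{3/2}(B_3)}$ the cost of a chart $\psi$. By Lemma \ref{lem:basic} and Corollary \ref{cor:cover}, it suffices to cover $M$ by cores of arbitrarily small total cost. A countable cover is enough, since $M$ is compact.

On a disc transverse to the flow take coordinates with $\omega=dx\wedge dy$. Given a point $q$ of the disc and $r,T>0$, consider the map
\begin{equation}\label{eq:box}
(x,y,z)\longmapsto\gamma_{2Tz}\big(q+2r(x,y)\big).
\end{equation}
If it is defined and injective on $B_3$, it is a chart. Its cost is then $Cr^2$, whatever $T$ is. Its core contains the orbits, for times in $[-T,T]$, of the disc of radius $r$ about $q$.

Fix $\varepsilon>0$. The periodic points form an invariant null set, so they meet each transverse disc in a null set. Working in finitely many short flow boxes, we cover them by the cores of countably many charts \eqref{eq:box} of total cost less than $\varepsilon$. The uncovered set $R$ is compact and has no periodic points.

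Let $S$ be a finite union of disjoint open transverse discs, of finite area, that meets every orbit. Each non-periodic orbit meets $S$ in a countably infinite set. The marker lemma \cite[Lemma 6.7]{KM} gives a decreasing sequence of Borel subsets of $S$ with empty intersection, each meeting every non-periodic orbit. Thus some open set $O\subset S$ of area less than $\varepsilon$ meets every non-periodic orbit. By compactness, $R\subset\gamma_{[-T,T]}(O')$ for some $T$ and some compact $O'\subset O$.

The compact set $O''=O'\cap\gamma_{[-T,T]}(R)$ has no periodic points, and $R\subset\gamma_{[-T,T]}(O'')$. For small $r$, the maps \eqref{eq:box} with $q\in O''$ are therefore injective. Let $q$ range over a maximal $r$-separated subset of $O''$. The discs of radius $r/2$ about these points are disjoint and lie in $O$. So the corresponding cores cover $R$ at a total cost of at most $C\varepsilon$.
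\end{proof}

\section{Dense sets of initial conditions}\label{s:data}

In this section $3/2\le p<\infty$.

\subsection{Prescribing the vorticity in a small ball}

\begin{lemma}\label{lem:insert}
Let $\sigma=0$ or $\sigma=\sigma_*$. The fields $u\in\Lev$ such that $\omega_u$ is a positive multiple of $\sigma$ on the ball $B_3$ of some chart are $W^{1,p}$-dense in $\Lev$.
\end{lemma}

\begin{proof}
Let $u\in\Lev$. In oriented coordinates centered at a point, write $\omega_u=d\beta$ with $\beta(0)=0$. Let $\chi$ be a compactly supported cutoff equal to $1$ on $B_3$, and let $\sigma_r$ be the image of $\sigma$ under $x\mapsto rx$. The exact forms
$$\eta_r=r^2\sigma_r-d\big(\chi(x/r)\beta\big)$$
are uniformly bounded, and their supports shrink to a point as $r\to0$. So $\eta_r\to0$ in $L^p$. Moreover $\omega_u+\eta_r=r^2\sigma_r$ on $B_{3r}$. We add to $u$ the fields given by \eqref{eq:hodge} and apply Lemma \ref{lem:correct}, with $D$ away from the point.
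\end{proof}

\subsection{Prescribing the homotopy class}
We need a version, with a pointwise bound, of McDuff's $h$-principle for non-vanishing closed two-forms \cite{Mc}. Its proof uses the basic lemma of convex integration \cite[Section 2.4.1]{Gr}, \cite[Chapter 3]{Sp}, in the following form. Let $\Omega\subset T^*M$ be an open set whose fibers are connected and contain $0$ in their convex hulls, and let $\theta$ be a section of $\Omega$. Then there is a smooth family $\zeta_\tau(q,s)\in\Omega_q$, with $\tau\in[0,1]$ and $s\in\R/\Z$, such that $\zeta_0(q,s)=\theta(q)$ and $\int_0^1\zeta_1(q,s)\,ds=0$.

\begin{lemma}\label{lem:convex}
Let $\omega$ be an exact two-form, $V$ a non-vanishing two-form and $\varepsilon>0$. There is a non-vanishing exact two-form $\omega'$, homotopic to $V$ through non-vanishing forms, such that $|\omega'-\omega|\le C|V-\omega|+\varepsilon$ at every point. The constant depends only on $(M,g)$.
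\end{lemma}

\begin{proof}
Let $x$ be a function, $\theta$ a one-form and $\varepsilon'>0$. We claim that there is a one-form $\beta$, with $|d\beta|\le|dx|(|\theta|+\varepsilon')+\varepsilon'$, such that $V-dx\wedge\theta+d\beta$ is non-vanishing and homotopic to $V$. Put
$$\Omega_q=\big\{\zeta\in T_q^*M:\ |\zeta|<|\theta(q)|+\varepsilon',\ \ V+dx\wedge(\zeta-\theta)\ne0\big\}.$$
This is a ball about $0$ with at most one affine line removed, and it contains $\theta(q)$. So we have a family $\zeta_\tau$ as above. Define
$$\beta(q)=\frac1N\int_0^{Nx(q)}\zeta_1(q,s)\,ds .$$
Since $\zeta_1$ has mean zero, $d\beta=dx\wedge\zeta_1(q,Nx)+O(1/N)$. The forms $V+dx\wedge(\zeta_\tau(q,Nx)-\theta)$ stay away from zero, uniformly in $\tau$ and $N$. This proves the claim for large $N$.

Now fix an embedding $(x_1,\dots,x_m):M\to\R^m$. We can write $V-\omega=\sum_jdx_j\wedge\theta_j$ with $|\theta_j|\le C|V-\omega|$. Apply the claim to each pair $(x_j,\theta_j)$ in turn, starting each time from the form produced by the previous step. The final form is $\omega'=\omega+\sum_jd\beta_j$.
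\end{proof}

\begin{prop}\label{prop:dense}
For every homotopy class $a$, the set $\Vah$ is $W^{1,p}$-dense in $\Lev$. In particular it is not empty.
\end{prop}

\begin{proof}
The set $\Lev$ is not empty by Lemma \ref{lem:correct}. Let $u\in\Lev$. By Lemma \ref{lem:insert} we may assume that $\omega_u$ has no zeros on some closed ball $D$. Trivialize $TM$, so that two-forms become maps $M\to\R^3$. Choose a non-vanishing form $V_0$ in the class $a$ that equals $\omega_u$ on $D$. Let $R>\sup|V_0|+\sup|\omega_u|$.

Take finitely many disjoint closed balls in $M\setminus D$ that fill almost all of its volume. Take them so small that on each one $\omega_u$ is close to a non-zero constant. Inside each ball, deform $V_0$ relative to the boundary, through maps into $\{0<|\xi|<R\}$, until it equals that constant outside a thin collar. In this way we obtain non-vanishing forms $V_n$ in the class $a$, equal to $\omega_u$ on $D$, with $V_n\to\omega_u$ in $L^p$.

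Lemma \ref{lem:convex} gives non-vanishing exact forms $\omega_n$ in the class $a$ that converge to $\omega_u$ in $L^p$, and uniformly on $D$. By \eqref{eq:hodge}, $\omega_n=\omega_{u_n}$ with $u_n\to u$ in $W^{1,p}$. Finally apply Lemma \ref{lem:correct} in the interior of $D$. There $|\omega_n|$ is bounded below, so for large $n$ the correction creates no zeros and does not change the homotopy class.
\end{proof}

\section{Applications to the Euler flow}\label{s:main}

\subsection{Non $W^{1,p}$-mixing for finite $p$}
The idea is to move a little of the energy and of the helicity into a ball where the flow is irrotational. There it has no effect on $\cT$, while the rest of the field is scaled down.

\begin{proof}[Proof of Theorem \ref{thm:integral}(3)]
Let $\cW\subset\Lev$ be open and non-empty. We may assume that it is bounded in $W^{1,p}$, so that $S=\sup_{\cW}\cT$ is finite. By Lemma \ref{lem:insert} and Proposition \ref{prop:positive}, $S>0$. For every $c<S$ the set $\cW\cap\{\cT>c\}$ is non-empty, and it is open by lower semicontinuity. It therefore suffices to find a non-empty open set $U\subset\cW$ with $\sup_U\cT<S$.

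By Lemma \ref{lem:insert} there is $u\in\cW$ such that $\omega_u=0$ on the ball $B_3$ of some chart. By Lemma \ref{lem:correct} there is $v\in\Lev$ supported in $\inte B_1$. On this ball $u$ is a gradient, so $\int_Mg(u,v)\mu=0$ and $\int_Mv^\flat\wedge\omega_u=0$. Hence
$$\hat u=\cos\vartheta\,u+\sin\vartheta\,v$$
belongs to $\Lev$ for every $\vartheta$. Fix $\vartheta>0$ so small that $\hat u\in\cW$ and $C\norm{\omega_{\hat u}}_{L^{3/2}(B_3)}\le S\cos\vartheta$, where $C$ is the constant of Proposition \ref{prop:surgery}.

Let $\hat u_n\in\Lev$ converge to $\hat u$ in $W^{1,p}$. Then $(\hat u_n-\sin\vartheta\,v)/\cos\vartheta$ converges to $u$. Lemma \ref{lem:correct} gives $s_n\to1$ and fields $w_n\to0$, supported in $\inte B_1$, such that
$$u_n=s_n\Big(\frac{\hat u_n-\sin\vartheta\,v}{\cos\vartheta}+w_n\Big)\in\Lev .$$
For large $n$ we have $u_n\in\cW$, and so $\cT(u_n)\le S$. Outside $B_1$ the field $\hat u_n$ equals $(\cos\vartheta/s_n)u_n$. By Proposition \ref{prop:surgery} and homogeneity,
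$$\cT(\hat u_n)\le\max\Big\{\frac{S\cos\vartheta}{s_n},\ C\norm{\omega_{\hat u_n}}_{L^{3/2}(B_3)}\Big\}+C\norm{\omega_{\hat u_n}}_{L^1(B_2\setminus B_1)} .$$
The last term tends to zero, because $\omega_{\hat u}$ vanishes on $B_2\setminus B_1$. Thus $\limsup\cT(\hat u_n)\le S\cos\vartheta<S$ for every such sequence. A small neighborhood of $\hat u$ in $\Lev$ is the required set $U$.
\end{proof}

\subsection{Local non-mixing in the $C^1$-topology}
The sets just constructed are $C^1$-open, but they do not fit in a small $C^1$-neighborhood. For $p=\infty$ we use a simpler quantity. Define
$$\cA(u)=\max_\nu\Big|\int_Mg(u,\curl u)\,d\nu\Big|,$$
where $\nu$ ranges over the probability measures invariant under the flow of $\curl u$. Derivatives along $\curl u$ integrate to zero against these measures, so $\cA$ is a first integral by \eqref{eq:kelvin}. It is upper semicontinuous in $C^1$: if $u_n\to u$ in $C^1$, every weak limit of invariant measures of the fields $\curl u_n$ is invariant under $\curl u$. If $\gamma$ is a closed vortex line of period $T$, then
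\begin{equation}\label{eq:action}
\cA(u)\ge\frac1T\Big|\int_\gamma u^\flat\Big|.
\end{equation}

\begin{prop}\label{prop:C1}
Every non-empty $C^1$-open set $\cW\subset\Vah$ contains non-empty open sets $U,U'$ with $\sup_U\cA<\inf_{U'}\cA$.
\end{prop}

\begin{proof}
Fix $u\in\cW$ and put $X=\curl u$. By upper semicontinuity at $u$, it is enough to find a non-empty open set $U'\subset\cW$ with $\inf_{U'}\cA>\cA(u)$. Let $\varepsilon>0$ be small. The constants $C$ below depend only on $u$ and $(M,g)$.

The maximum that defines $\cA(u)$ is attained at an ergodic measure. Take a recurrent point that is generic for it, and close a long, almost closed piece of its orbit during the last unit of time. We obtain a loop $\gamma:\R/T\Z\to M$ with $|\dot\gamma-X|<\varepsilon$, for which $T^{-1}|\int_\gamma u^\flat|$ is as close to $\cA(u)$ as we wish. After a $C^1$-small perturbation, $\gamma$ is embedded and $\int_\gamma u^\flat\ne0$. The second condition can be achieved because $du^\flat$ has no zeros. Whether or not $\cA(u)$ vanishes, we can thus arrange that
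\begin{equation}\label{eq:gain}
\frac{1+\varepsilon}T\Big|\int_\gamma u^\flat\Big|>\cA(u).
\end{equation}

We now turn $\gamma$ into a slightly faster vortex line. Along $\gamma$ put $X'=(1+\varepsilon)\dot\gamma-X$, so that $|X'|\le C\varepsilon$. Let $Z$ be a smooth extension of $-\frac14X'_\parallel-\frac12X'_\perp$, where the subscripts denote the components tangent and normal to $\gamma$. Let $r$ be the distance to $\gamma$, and let $\chi$ be a fixed cutoff equal to $1$ near $0$. For small $\delta$ define
$$v_\delta=\curl\big(\chi(r/\delta)\,r^2Z\big)\in\Xmu .$$
The field $r^2Z$ vanishes to second order on $\gamma$. So at points of $\gamma$ we can use the Euclidean formula $\curl\curl=\nabla\operatorname{div}-\nabla^2$. It shows that on $\gamma$ we have $v_\delta=0$ and $\curl v_\delta=2Z_\perp-4Z=X'$. For small $\delta$ we also have $\norm{v_\delta}_{C^1}\le C\varepsilon$. The support of $v_\delta$ shrinks to $\gamma$, so $v_\delta\to0$ in $W^{1,3/2}$. The curve $\gamma$ is a vortex line of $u+v_\delta$ with period $T/(1+\varepsilon)$.

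Next we make this orbit non-degenerate. Take flow box coordinates $(x,y,z)$ in which the vorticity form is $dx\wedge dy$ and $\gamma$ is the $z$-axis. Add to this form a small multiple of $d\big(\chi_1(x^2+y^2)\,dz\big)$, where the factor $\chi_1\ge0$ is a bump function in the box. This keeps the orbit and its period, and it composes the linearized return map with a rotation by a small angle $\vartheta\neq0$. The trace of the composition is a linear combination of $\cos\vartheta$ and $\sin\vartheta$, so it differs from $2$ for small $\vartheta\ne0$. We take the multiple so small that the field $v'_\delta$ given by \eqref{eq:hodge} has $\norm{v'_\delta}_{C^1}\le\delta$.

Apply Lemma \ref{lem:correct} to $u+v_\delta+v_\delta'$ as $\delta\to0$, with $D$ disjoint from $\gamma$. For small $\delta$ we get $u'\in\Lev$ with $\norm{u'-u}_{C^1}\le C\varepsilon$. If $\varepsilon$ was chosen small, then $u'\in\cW$. The curve $\gamma$ is a closed vortex line of $u'$ whose linearized return map does not have the eigenvalue $1$. By \eqref{eq:gain}, the right-hand side of \eqref{eq:action} for $u'$ and this orbit exceeds $\cA(u)$.

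The orbit has non-zero fixed point index. As in \cite[Section 3.3]{CT}, every field that is $C^0$-close to $\curl u'$ then has a closed orbit $C^1$-close to $\gamma$, with nearly the same period. By \eqref{eq:action}, a small $C^1$-neighborhood of $u'$ is the required set $U'$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\Vah$ is non-empty by Proposition \ref{prop:dense}. Let $I=\cT$ if $p<\infty$, and $I=\cA$ if $p=\infty$. Every non-empty open set $\cW$ of the space under consideration contains non-empty open sets $U_1,\cW_1$ with $\sup_{U_1}I<\inf_{\cW_1}I$. For $\Lev$ this is Theorem \ref{thm:integral}(3). For $\Vah$ it follows by density (Proposition \ref{prop:dense}) if $p<\infty$, and it is Proposition \ref{prop:C1} if $p=\infty$.

Repeat the argument in $\cW_1$ to obtain $U_2,\cW_2$, and so on. The sets $I(U_i)$ are pairwise disjoint. Since $I$ is a first integral, no solution passes through two different sets $U_i$.
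\end{proof}

\begin{Remark}
The theorem of \cite{CT} also covers velocities of class $C^k$, with $k>1$ not an integer. For $p<\infty$ so does Theorem \ref{thm:main}. Indeed, Definition \ref{def:T} and Lemma \ref{lem:basic} apply to continuous two-forms and $C^1$ diffeomorphisms. By smoothing and the proof of Lemma \ref{lem:correct}, smooth fields are $C^1$-dense in the $C^k$ version of $\Vah$. By lower semicontinuity, an upper bound for $\cT$ on the smooth part of an open set holds on all of it, and a strict lower bound at a point holds near that point.
\end{Remark}

\begin{Remark}\label{rem:sharp}
Let $M$ be the round sphere and $1\le p<3/2$. Then any two non-empty $L^p$-open sets of exact two-forms contain forms that are related by a diffeomorphism isotopic to the identity. To see this, cut off as in Lemma \ref{lem:insert} to find $\omega_1$ in the first set vanishing near the north pole, and $\omega_2$ in the second vanishing near the south pole. Let $F_r$ be the dilation by $r$ in stereographic coordinates centered at the south pole. As $r\to0$, the forms $(F_r)_*\omega_1$ and $F_r^*\omega_2$ have $L^p$-norm $O(r^{3/p-2})$, which tends to zero. The map $F_r$ carries $\omega_1+F_r^*\omega_2$ to $(F_r)_*\omega_1+\omega_2$.

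Thus no functional with the invariance of Lemma \ref{lem:basic} can separate two such open sets. Since $F_r$ does not preserve the volume, this argument does not show that the Euler flow mixes for $p<3/2$.
\end{Remark}

\end{document}
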